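# Two closed trajectories on symmetric star-shaped energy surfaces in $\mathbf R^6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact star-shaped hypersurface in $\mathbf R^6$ which is symmetric with respect to the origin carries at least two geometrically distinct closed characteristics. No convexity, index or non-degeneracy condition is imposed. The same holds for any free linear symplectic action of a nontrivial finite cyclic group, so every Reeb flow on a standard five-dimensional lens space has two prime closed orbits. Without symmetry, we show that a unique closed characteristic would have mean index at most $1/2$, and that all its Floquet multipliers would be roots of unity different from $1$.

## 1. Introduction and main results

Let $\mathcal H_{st}(2n)$ be the set of smooth compact hypersurfaces $\Sigma\subset\mathbf R^{2n}=\mathbf C^n$ which bound a neighborhood of the origin and are transverse to the radial direction. Let $H$ be positively homogeneous of degree $2$ with $H^{-1}(1)=\Sigma$. A *closed characteristic* on $\Sigma$ is a solution $(\tau,y)$ of
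$$\dot y=JH'(y),\qquad y(\tau)=y(0)\in\Sigma,\qquad \tau>0,\tag{1.1}$$
where $J$ is multiplication by $\sqrt{-1}$. It is *prime* if $\tau$ is its minimal period. Two closed characteristics are *geometrically distinct* if their images differ, and $\mathcal T(\Sigma)$ denotes the set of these images. By *Floquet multipliers* we mean the $2n-2$ eigenvalues of the linearized Poincaré map.

The basic conjecture in this subject is
$${}^\#\mathcal T(\Sigma)\ge n,\qquad\forall\,\Sigma\in\mathcal H_{st}(2n).\tag{1.2}$$
P. Rabinowitz [Rab] obtained one closed characteristic. For strictly convex $\Sigma$, a second one was found by I. Ekeland and H. Hofer [EkH], among others, and Y. Long and C. Zhu [LoZ] found $[n/2]+1$. When moreover $\Sigma=-\Sigma$, C. Liu, Y. Long and C. Zhu [LLZ] proved (1.2), and W. Wang [Wan] proved that there are two symmetric closed characteristics. Recently E. Çineli, V. Ginzburg and B. Gürel [CGG] proved (1.2) for all dynamically convex hypersurfaces.

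Much less is known without a convexity or index condition. The case $n=2$ of (1.2) was settled in [CGH] and [GHHM]. For non-degenerate $\Sigma$, there are two closed characteristics in every dimension $2n\ge4$ (cf. [AGKM]), and three in $\mathbf R^6$ by [DLLQW]. For degenerate $\Sigma$, even the existence of a second one is an open problem when $n\ge3$, as is stressed in [ALM] and [CGG]. In the presence of a free linear cyclic symmetry, M. Abreu, H. Liu and L. Macarini [ALM] obtained one symmetric closed characteristic in general, and two under dynamical convexity.

We solve the problem of the second closed characteristic for symmetric hypersurfaces in $\mathbf R^6$.

**Theorem 1.1.** *Let $\Sigma\in\mathcal H_{st}(6)$ be invariant under a matrix $P\in{\rm Sp}(6)$ of prime order $p$ which does not have the eigenvalue $1$. Then ${}^\#\mathcal T(\Sigma)\ge2$. In particular, this holds whenever $\Sigma=-\Sigma$.*

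**Corollary 1.2.** *Every contact form defining the standard contact structure on $\mathbf RP^5$, or on any lens space $S^5/\mathbf Z_m$ with $m\ge2$, has at least two prime closed Reeb orbits.*

Half of the proof needs no symmetry and gives the following.

**Theorem 1.3.** *Suppose that $\Sigma\in\mathcal H_{st}(6)$ and ${}^\#\mathcal T(\Sigma)=1$. Then all Floquet multipliers of the prime closed characteristic are roots of unity different from $1$, and its mean index lies in $(0,1/2]$.*

We are not able to exclude this last configuration for non-symmetric $\Sigma$, and we do not reach the bound $3$ predicted by (1.2).

Suppose there is only one closed characteristic. Comparing the Morse relations in low degrees with those one period later, as Y. Long and H. Duan [LoD] did for closed geodesics, we find that one cancellation is lost in odd degree. Localization at a large prime, with integral coefficients, shows that this is impossible if all the cancelling pairs in degree $1$ are present at the same level (Proposition 4.1). This gives Theorem 1.3. Localization for $\mathbf Z_p\times\mathbf Z_p$ shows that the twisted boundary value problems admit no cancellations at all (Proposition 4.4). This forces the mean index to be at least $2/3$ and gives Theorem 1.1.

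The use of Smith theory when there are finitely many closed characteristics comes from [CGG]. Lemma 4.3 is a version of Borel's dimension formula, and we iterate it much as E. Shelukhin [She] iterates his inequality for the total bar length.

We write $[a]$ for the integer part of $a$, $\mathbf F_q$ for the field with $q$ elements, and $\mathbf Z_{(q)}$ for the integers localized at the prime $q$. Equivariant homology is Borel homology. Coefficients are rational unless stated otherwise, and $u$ is the generator of $H^2(BS^1)$.

## 2. A variational structure for closed characteristics

From now on $\Sigma\in\mathcal H_{st}(6)$ is fixed, and we assume

**(F) There is exactly one prime closed characteristic $y$ on $\Sigma$.**

After a dilation, $y$ has period $1$. In the situation of Theorem 1.1 we may take $P$ unitary. By (F), $P$ preserves the image of $y$, so after replacing $P$ by a power we have
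$$y(s+1/p)=Py(s).\tag{2.1}$$
The index $g$ below runs over $\mathbf Z_p$. When no symmetry is assumed, only $g=0$ occurs. We omit the subscript $g$ when $g=0$.

Let
$$E_g=\{z\in L^2_{loc}(\mathbf R,\mathbf C^3)\mid z(s+1)=P^gz(s)\}.$$
Time translation defines a circle action on $E_g$, the circle being $\mathbf R/\mathbf Z$ if $g=0$ and $\mathbf R/p\mathbf Z$ otherwise. We use the saddle point reduction of [AmZ].

Let $A=-J\,d/ds$. Let $V=V_g$ be the sum of the eigenspaces of $A$ with eigenvalues in $[-R,R]$, let $V_{\le0}$ be the part with non-positive eigenvalues, and let $\Pi$ be the projection onto $V^\perp$. The map $H'$ has a global Lipschitz constant $\Lambda$. So for $0\le t<R/\Lambda$ and $v\in V$, the equation $z=v+tA^{-1}\Pi H'(z)$ has a unique solution $z$. Put
$$f_t(v)=\frac12\langle Az,z\rangle-t\int_0^1H(z)\,ds,\qquad Y_g(t)=\{f_t<0\},\qquad X_g(t)=(V,Y_g(t)).$$
The cutoff $R$ is always taken large compared with the levels $t$ under consideration.

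The function $f_t$ is $C^1$, homogeneous of degree $2$, and invariant under the circle and under $P$. Moreover $\partial_tf_t(v)=-\int H(z)<0$ for $v\ne0$. Its nonzero critical points correspond to nonzero solutions of $\dot z=tJH'(z)$ in $E_g$. It is smooth near them, because these solutions avoid the origin.

On the unit sphere of $V$, the equation $f_t(v)=0$ defines $t$ as a proper $C^1$ function $\rho(v)$ with values in $(0,R/\Lambda)$. Thus $Y_g(t)$ changes with $t$ as the sublevel sets of $\rho$ do. By (F) and (2.1), the critical levels are the positive integers $k$ if $g=0$, and the numbers $k/p$ with $k\equiv g \pmod p$ if $g\neq0$. Each carries one critical circle, with isotropy group $\mathbf Z_k$. All other levels are called regular. We write $Y_g(0+)$ for $Y_g(\epsilon)$ with $\epsilon>0$ small.

**Lemma 2.1.** *The following hold up to equivariant homotopy equivalence.*

*(i) Increasing $R$ multiplies the pairs $X_g(t)$ by $(W,W\setminus0)$, where $W$ is a complex representation independent of $t$.*

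*(ii) $X_g(0+)=(V_{\le0},V_{\le0}\setminus0)$.*

*(iii) For every $t$ and all large $t'$, the inclusion $X_g(t)\subset X_g(t')$ factors through a pair $(W,W\setminus0)$, where $W$ is a complex representation and $\dim W-\dim V_{\le0}$ is as large as we please.*

*(iv) The fixed point set of $z\mapsto z(\cdot+1/q)$ in $X(qt)$ is $X(t)$. The fixed point set of $z\mapsto P^{-g}z(\cdot+1/p)$ in $X(pt)$ is $X_g(t)$. Here the cutoff is divided by $q$ and $p$ respectively.*

**Proof.** For (i), the new function is strictly convex in the added positive modes and strictly concave in the added negative modes, and its saddle value is the old function. We take for $W$ the span of the added negative modes.

For (ii), deform $H$ linearly to $|z|^2$. For small $t$, no nonzero solution appears during the deformation.

For (iii), note that $f_t$ decreases when $tH$ increases. Insert a function $r|z|^2$ between $tH$ and $t'H$, with $r$ large and $2r$ not an eigenvalue of $A$.

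Finally, (iv) follows by rescaling time. ∎

We subtract the even number $\dim_{\mathbf R}V_{\le0}-4$ from all homological degrees and Morse indices. By (i), the resulting groups do not depend on $R$. The homology of $X_g(0+)$ then lies in degree $4$.

Consider the critical circle at level $k$ for $g=0$. Let $\mu_k$ and $\nu_k$ be the index and nullity of $\rho$ on a slice, and let $A_k$ be the graded critical group of $\rho$ on the slice. The equivariant splitting lemma writes $\rho$ as a non-degenerate quadratic form plus a function $h_k$ on the null space. Define the *critical module*
$$L_k=H^{S^1}_*\big(Y(k+\epsilon),Y(k-\epsilon)\big).$$
For $p\nmid k$, define $\mu'_k,\nu'_k,L'_k$ in the same way from the circle at level $k/p$ in $E_g$, where $g\equiv k$.

We recall the Gromoll–Meyer theory [GrM1], [GrM2] in the form we need.

**Lemma 2.2.** *The following hold, and likewise for the primed objects.*

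*(i) $A_k$ is finitely generated. If $h_k$ has a local minimum or maximum at $0$, then $A_k$ is $\mathbf Z$ in degree $\mu_k$ or $\mu_k+\nu_k$ respectively. Otherwise it lies in degrees strictly between these two. In particular, it lies in a single degree if $\nu_k\le2$.*

*(ii) Over a coefficient ring in which $k$ is invertible, the equivariant homology of $(Y(k+\epsilon),Y(k-\epsilon))$ is the $\mathbf Z_k$-invariant part of the critical group. Over any field, the ordinary homology of this pair lies in degrees $[\mu_k,\mu_k+\nu_k+1]$ and has at most twice the dimension of the critical group.*

*(iii) If $j\mid k$, then $h_j$ is the restriction of $h_k$ to the fixed space of $\mathbf Z_{k/j}$, up to a positive factor. If moreover $\nu_j=\nu_k$, then $A_j$ and $A_k$ agree up to the shift $\mu_k-\mu_j$. If in addition $j\equiv k\pmod 2$, this shift is even, and $L_j$ and $L_k$ agree up to it.*

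*(iv) If $h_k$ has a local extremum at $0$, then $L_1=\mathbf Q$. In this case $L_k=\mathbf Q$ if the degrees of $A_k$ and $A_1$ have the same parity, and $L_k=0$ otherwise.*

Here (ii) holds because a neighborhood of the critical circle is the mapping torus of the generator of $\mathbf Z_k$ acting on the slice. The parity statements follow because this generator preserves the orientation of an invariant subspace exactly when its fixed space there has even codimension.

By Lemma 2.1(ii), (iii) and the Thom isomorphism, the direct limit of $H_*^{S^1}(Y_g(t),Y_g(0+))$ as $t\to\infty$ is $\mathbf Q$ in degrees $4,6,8,\dots$ and zero in the other degrees. Decompose this family of vector spaces into interval modules, called *bars*. There is one infinite bar in each of the degrees $4,6,8,\dots$, and no other infinite bar.

Let $g=0$. A finite bar of degree $d$ is an interval $(k,k']$. It accounts for one dimension of $L_k$ in degree $d$ and for one dimension of $L_{k'}$ in degree $d+1$. An infinite bar accounts for one dimension at its starting level. The bars exhaust all the $L_k$.

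Let $M_d$ be the total dimension of the $L_k$ in degree $d$, and let $\beta_d$ be the number of finite bars of degree $d$. Put $b_d=1$ for $d=4,6,\dots$ and $b_d=0$ otherwise. Then
$$M_d=b_d+\beta_d+\beta_{d-1}.\tag{2.2}$$
The same description applies to each $g\ne0$.

## 3. Index iteration theory

The number $\mu_k$ is the Conley–Zehnder index of the iterate $y^k$, extended lower semicontinuously to degenerate orbits. The number $\nu_k$ is the geometric multiplicity of the eigenvalue $1$ of the linearized Poincaré map of $y^k$ (cf. [Lon, Chapter 6], [Vit]).

Let $\lambda_1^{\pm1},\lambda_2^{\pm1}$ be the Floquet multipliers of $y$, and let $2c$ be its mean index. We use the following consequence of Long's iteration formula [Lon, Theorem 8.3.1].

There are real numbers $\varphi_1,\varphi_2$ with $\varphi_1+\varphi_2=c$, such that $\lambda_l=e^{2\pi\sqrt{-1}\varphi_l}$ if $|\lambda_l|=1$, and $2\varphi_l\in\mathbf Z$ otherwise. Put
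$$m_{l,k}=\begin{cases}2[k\varphi_l]+1,&\text{if }|\lambda_l|=1\text{ and }\lambda_l^k\ne1,\\ 2k\varphi_l,&\text{otherwise},\end{cases}$$
$$m_k=m_{1,k}+m_{2,k},\qquad e_k={}^\#\{l\mid\lambda_l^k=1\}.$$
Then
$$m_k-e_k\le\mu_k\le\mu_k+\nu_k\le m_k+e_k,\tag{3.1}$$
and $\mu_k-m_k$ depends only on the set $\{l\mid\lambda_l^k=1\}$. In particular, $L_k$ lies in degrees $[2kc-2,\,2kc+2]$, and the endpoints can occur only if $e_k=2$.

Fix an even integer $N>0$ divisible by the order of every $\lambda_l$ which is a root of unity. Apply Lemma 2.2(iii) with $j=\gcd(k,N)$. It shows that the $A_k$ have finitely many types up to shift, and that the Euler characteristic $\chi_k$ of $L_k$ is $N$-periodic in $k$.

The next lemma is the resonance identity of [Vit], [LLW] for a single orbit.

**Lemma 3.1.** *We have $c>0$ and $\chi_1+\dots+\chi_N=cN$.*

**Proof.** By (2.2), the $L_k$ occur in arbitrarily high degrees, so $c>0$. Hence the $M_d$, and with them the $\beta_d$, are bounded and vanish for $d\le-2$. By (2.2), $\sum_{d\le D}(-1)^dM_d=D/2+O(1)$. By (3.1), the same sum equals $\sum_{k\le D/2c}\chi_k+O(1)$. Let $D\to\infty$. ∎

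**Lemma 3.2.** *We have $\nu_N>0$, and $h_N$ has no local extremum at $0$.*

**Proof.** Suppose not. By Lemma 2.2(iii), all the $h_k$ have local extrema of the same type. By Lemma 2.2(iv), $L_1=\mathbf Q$, every $L_k$ has dimension at most one, and all occur in degrees of the same parity. So there are no finite bars, and $L_1$ has degree at least $4$. Lemma 3.1 gives $c\le1$, while the degree of $L_1$ is at most $2c+2$. Hence $c=1$ and $e_1=2$. That is, $y$ has mean index $2$ and all its multipliers equal $1$.

We exclude this case by Floer theory, which is used only here. Let $\psi$ be the germ of the Poincaré map of $y$, let $HF_*(\psi^k)$ be its local Floer homology, and let $HC_*(y^k)$ be the local equivariant symplectic homology. All are graded by the Conley–Zehnder index. The following facts are known.

(a) $HC_*(y)\cong HF_*(\psi)$, and $\dim HC_d(y^k)\le\dim HF_d(\psi^k)$ ([HrM], [GiG2]).

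(b) Since $d\psi$ is unipotent and the mean index is $2$, the group $HF_*(\psi)$ lies in degrees $[0,4]$, and $HF_*(\psi^k)$ is its shift by $2(k-1)$ ([GiG1]).

(c) The groups $HC_*(y^k)$ form the first page of the action spectral sequence converging to the positive equivariant symplectic homology. The latter is $\mathbf Q$ in degrees $4,6,\dots$ and zero otherwise (cf. [GiG2]).

(d) If $HF_4(\psi)\neq0$, then $y$ is a prime symplectically degenerate maximum, and ${}^\#\mathcal T(\Sigma)=\infty$ ([GHHM]).

By (a)–(c), $HC_*(y)\neq0$. Let $d$ be its lowest degree. All higher iterates lie in degrees at least $d+2$, so $HC_d(y)$ survives in the spectral sequence. Thus $d=4$, and (d) contradicts (F). ∎

By Lemma 3.2, one of the $\lambda_l$ is a root of unity. Since $c$ is rational by Lemma 3.1, both $\varphi_1$ and $\varphi_2$ are rational. So $N\varphi_l\in\mathbf Z$ for $l=1,2$, and
$$L_{k+N}\text{ is }L_k\text{ shifted by }2cN.\tag{3.2}$$
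Lemma 3.2, Lemma 2.2(i), (iii) and (3.1) also give:
$$\text{if }\nu_k=\nu_N,\text{ then }L_k\text{ lies in degrees }[m_k-e_k+1,\ m_k+e_k-1].\tag{3.3}$$

**Proposition 3.3.** *For every positive multiple $T$ of $N$, we have $\beta_{2cT+1}=\beta_1-1$.*

**Proof.** Put $D=2cT$, a positive even integer. For $k\le T$, the module $L_k$ lies in degrees at most $D+1$. This follows from (3.1) if $k<T$ and from (3.3) if $k=T$. Using (3.2), Lemma 3.1 and (2.2), we get
$$\sum_{d\le D+1}(-1)^dM_d=\sum_{k\le T}\chi_k+\sum_{d\le1}(-1)^dM_d=\frac D2-\beta_1 .$$
By (2.2), the left side also equals $D/2-1-\beta_{D+1}$. ∎

## 4. Two consequences of the localization theorem

### 4.1. Localization at a large prime

This subsection uses no symmetry.

**Proposition 4.1.** *No regular level lies in all the bars of degree $1$.*

**Proof.** Proposition 3.3 gives $\beta_1\geq 1$, so it suffices to treat the levels $k+\frac12$ with $k\ge1$. Let $s$ be the number of bars of degree $1$ containing $k+\frac12$, and put $Z=(Y(k+\frac12),Y(0+))$. Thus $s=\dim H^1_{S^1}(Z)$. We will find a multiple $T$ of $N$ with $\beta_{2cT+1}\ge s$. Proposition 3.3 then gives $s\le\beta_1-1$, as required.

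*Step 1.* The finite-dimensional graded $\mathbf Q[u]$-module $H^*_{S^1}(Z)$ is a sum of shifted modules $\mathbf Q[u]/(u^j)$ with $j\ge1$. At least $s$ of them lie in odd degrees. The integral equivariant cohomology is finitely generated over $\mathbf Z[u]$, so the same decomposition holds over $\mathbf Z_{(q)}$ for every large prime $q$. We fix such a $q$, to be enlarged below, and use $\mathbf Z_{(q)}$-coefficients for the rest of the proof.

Let $Z^{(q)}$ be the pair $Z$ with the circle acting through its $q$-th power map. Its Borel construction is the pull-back of that of $Z$ under a map $BS^1\to BS^1$ which sends $u$ to $qu$. Apply the Eilenberg–Moore spectral sequence. Its higher Tor terms vanish, because $q^ju^j$ is not a zero divisor in $\mathbf Z_{(q)}[u]$. So each summand is replaced by $\mathbf Z_{(q)}[u]/(q^ju^j)$. Hence, in every large odd degree, $H^*_{S^1}(Z^{(q)})$ is one and the same finite $q$-group $F$, which needs at least $s$ generators.

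*Step 2.* Put $t_1=qk+\frac12$ and $t_2=qk+q-\frac12$. By Lemma 2.1(iv), $Z^{(q)}$ is the $\mathbf Z_q$-fixed part of $(Y(t_1),Y(0+))$. All other points have finite isotropy groups of order prime to $q$. So the two pairs have the same equivariant cohomology in large degrees.

The ordinary cohomology of $(Y(t_1),Y(0+))$ vanishes above degree $2cqk+4$. By the Gysin sequence, multiplication by $u$ is an isomorphism above that degree. Therefore
$$H^d_{S^1}(Y(t_1),Y(0+))\cong F\qquad\text{for all odd }d>2cqk+4.$$

Choose a multiple $T$ of $N$ with $|T-qk-q/2|\le N$, and put $d=2cT+1$. For large $q$ we have
$$2cqk+6<d<2c(qk+q)-6.\tag{4.1}$$
The critical levels above $t_2$ then do not affect cohomology in degree $d$. Since $d$ is odd, Lemma 2.1(ii), (iii) and the Thom isomorphism give $H^d_{S^1}(Y(t_2),Y(0+))=0$. The exact sequence of the triple now yields an injection
$$F\hookrightarrow H^{d+1}_{S^1}(Y(t_2),Y(t_1)).\tag{4.2}$$

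*Step 3.* The critical levels $j$ between $t_1$ and $t_2$ are prime to $q$. The $A_j$ have finitely many types, so they have no $q$-torsion when $q$ is large. By Lemma 2.2(ii), the equivariant cohomology contributed by the level $j$ is therefore a free $\mathbf Z_{(q)}$-module with the same graded rank as $L_j$.

Taking successive mapping cones, we obtain a filtered complex $C^*$ of free modules which computes $H^*_{S^1}(Y(t_2),Y(t_1))$ and has these modules as its graded pieces. By (4.1), every $L_j$ which is nonzero in degree $d-1$, $d$ or $d+1$ has $t_1<j<t_2$. Hence the differential $C^d\to C^{d+1}$ has rank $\beta_d$.

The torsion of its cokernel is thus generated by at most $\beta_d$ elements. By (4.2), this torsion contains $F$. So $\beta_d\ge s$. ∎

**Corollary 4.2.** *There are integers $k_1<k_2\le k_3<k_4$ such that $L_{k_1}$ and $L_{k_3}$ are nonzero in degree $1$, while $L_{k_2}$ and $L_{k_4}$ are nonzero in degree $2$.*

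**Proof.** There are finitely many bars of degree $1$, all of them finite. If they met pairwise, they would contain a common half-integer. So two of them, $(k_1,k_2]$ and $(k_3,k_4]$, are disjoint. ∎

### 4.2. Localization for the symmetry group

Assume now the symmetry of Theorem 1.1. Let $\Gamma\cong\mathbf Z_p$ be the group generated by $P$. It acts freely on $V\setminus0$. Let $w\in H^2(B\Gamma;\mathbf F_p)$ be the standard generator. For regular $t$, let $\tau_g(t)$ be the dimension of the part of $H^*_\Gamma(X_g(t);\mathbf F_p)$ annihilated by some power of $w$.

**Lemma 4.3.** *The function $\tau_0$ is bounded, and for every regular level $pt$ of $X$,*
$$\tau_0(pt)\ge\sum_{g\in\mathbf Z_p}\tau_g(t).\tag{4.3}$$

**Proof.** All coefficients are in $\mathbf F_p$.

The homology of $X(t)$ is built from $X(0+)$ and the critical levels below $t$, so it lies in degrees at most $2ct+4$. By Lemma 2.1(iii), it is also the direct limit of $H_*(Y(t'),Y(t))$, so it lies in degrees at least $2ct-2$. Only boundedly many levels contribute to this range, so the total Betti number of $X(t)$ is bounded.

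Consequently $H^*_\Gamma(X(t))$ has bounded dimension in each degree and vanishes below degree $2ct-2$. Multiplication by $w$ is injective on it above degree $2ct+4$. Thus $\tau_0$ is bounded.

To prove (4.3), let $G=\Gamma\times S^1$ and $G'=\Gamma\times\mathbf Z_p\subset G$. The subgroups of order $p$ are $\Gamma$ and the groups $K_g$, $g\in\mathbf Z_p$, generated by the maps $z\mapsto P^{-g}z(\cdot+1/p)$. For each $g$ there is a linear form $\ell_g=w+a_gu$ which restricts to zero on $K_g$, and the constants $a_g\in\mathbf F_p$ are distinct. Put $f=\prod_g\ell_g$ and
$$\mathcal M=H^*_G(X(pt)),\qquad \mathcal M'=H^*_{G'}(X(pt)).$$
These are finitely generated $\mathbf F_p[w,u]$-modules. Let $\mathcal M_f$ and $\mathcal M'_f$ be the submodules of elements annihilated by a power of $f$. Since $f$ is monic in $w$, they are finitely generated over $\mathbf F_p[u]$. Below, "rank" means rank over this ring.

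The class $f$ restricts to zero on the isotropy group of every nonzero point. The localization theorem (cf. [AlP, Chapter 3]) gives $\mathcal M[f^{-1}]\cong H^*(BG)[f^{-1}]$. So $u$ is injective on $\mathcal M/\mathcal M_f$, and $\mathcal M_f/u\mathcal M_f$ embeds in $\mathcal M/u\mathcal M$. The latter embeds in $H^*_\Gamma(X(pt))$ by the Gysin sequence. Since $f\equiv w^p\pmod u$, the image of $\mathcal M_f$ is annihilated by a power of $w$. Hence
$$\tau_0(pt)\ge\dim \mathcal M_f/u\mathcal M_f\ge{\rm rank}\,\mathcal M_f.$$

The Gysin sequence for $G'\subset G$ has Euler class $pu=0$. It is therefore a short exact sequence $0\to\mathcal M\to\mathcal M'\to\mathcal M\to0$, up to a shift of degree. It follows that
$${\rm rank}\,\mathcal M'_f\le2\,{\rm rank}\,\mathcal M_f.$$

Finally, $\mathcal M'_f\otimes\mathbf F_p(u)$ is the sum of its $\ell_g$-primary parts. To compute one of them, invert $u$ and the forms $\ell_{g'}$ with $g'\ne g$. By the localization theorem and Lemma 2.1(iv), we may then replace $X(pt)$ by its $K_g$-fixed part $X_g(t)$. Since $G'=\Gamma\times K_g$,
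$$H^*_{G'}(X_g(t))=H^*_\Gamma(X_g(t))\otimes H^*(BK_g).$$
Here $\ell_g$ acts as $w$ on the first factor, and the second factor has rank $2$. So the $\ell_g$-primary part has dimension $2\tau_g(t)$, and ${\rm rank}\,\mathcal M'_f=2\sum_g\tau_g(t)$. This proves (4.3). ∎

Let $\kappa_1^{\pm1},\kappa_2^{\pm1}$ be the eigenvalues of the linearized Poincaré map of $y$ in the quotient $\Sigma/\Gamma$, ordered so that $\kappa_l^p=\lambda_l$. The nullity $\nu'_k$ is the geometric multiplicity of $1$ for the $k$-th power of this map.

**Proposition 4.4.** *Every $L'_k$ lies in even degrees.*

**Proof.** Let $g\ne0$ and suppose that $\tau_g(t)=0$. The group $\Gamma$ is the subgroup of order $p$ of the circle acting on $E_g$. By the Gysin sequence, $H^*_{S^1}(X_g(t);\mathbf F_p)$ embeds in $H^*_\Gamma(X_g(t);\mathbf F_p)$, with $u$ going to a nonzero multiple of $w$. So it has no $u$-torsion. By localization, it is then a nonzero graded submodule of $\mathbf F_p[u]$, hence free on one generator of even degree.

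Thus $H^*(X_g(t);\mathbf F_p)$ is one-dimensional and lies in even degree. The same then holds over $\mathbf Q$. So $H^*_{S^1}(X_g(t))$ is free over $\mathbf Q[u]$ on one generator of even degree.

Suppose that $\tau_g$ vanishes on both sides of the critical level $k/p$. The restriction map between the two free modules becomes an isomorphism after inverting $u$, so it is injective. Its cokernel is the dual of $L'_k$, which therefore lies in even degrees.

Now assume that some $L'_k$ has an odd part, and let $g\equiv k$. Let $N'$ be an even multiple of the orders of those $\kappa_l$ which are roots of unity. By Lemma 2.2(iii), $L'_j$ has an odd part for every $j\equiv k\pmod{pN'}$. For each such $j$, we have $\tau_g\ge1$ on one of the two unit intervals adjacent to $j/p$. Hence there is a $\delta>0$ such that
$$\int_1^p\tau_g(p^it)\,dt\ge\delta\qquad\text{for all large }i.$$
On the other hand, iterating (4.3) gives
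$$\sum_{i=0}^{I-1}\tau_g(p^it)\le\tau_0(p^It)\le\sup\tau_0<\infty$$
for every $I$ and almost every $t$. Integrating over $[1,p]$ and letting $I\to\infty$ gives a contradiction. ∎

## 5. Proof of the main theorems

**Proof of Theorem 1.3.** Take $k_1<k_2\le k_3<k_4$ from Corollary 4.2. We first exclude two cases, up to exchanging $\lambda_1$ and $\lambda_2$.

**Case 1.** *$|\lambda_2|\ne1$.*

If $\lambda_1^k\ne1$, then $\nu_k=0$, and by Lemma 2.2(iv) any nonzero $L_k$ has the parity of $\mu_1$. If $\lambda_1^k=1$, then $\nu_k=\nu_N$ and $e_k=1$, so $L_k$ lies in degree $2kc$ by (3.3).

By parity, one of the pairs $\{k_1,k_3\}$ and $\{k_2,k_4\}$ consists of levels of the second kind. This is impossible, since two different levels of that kind have different degrees.

**Case 2.** *$\lambda_2=1$ and $|\lambda_1|=1$.*

Here $\lambda_1=e^{2\pi\sqrt{-1}c}$. If $kc\notin\mathbf Z$, then $\nu_k=\nu_1\le2$, the number $m_k$ is odd, and $\mu_k-m_k$ does not depend on $k$. By Lemma 2.2(i), (iii), all these $L_k$ lie in degrees of one parity. If $kc\in\mathbf Z$, then $L_k$ lies in degrees $[2kc-1,2kc+1]$ by (3.3). So it can be nonzero in degree $1$ or $2$ only when $kc=1$.

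By parity, one of the two pairs consists of two different solutions of $kc=1$, which is absurd.

Thus $\lambda_1$ and $\lambda_2$ lie on the unit circle and differ from $1$. As the $\varphi_l$ are rational, they are roots of unity, of orders $q_1,q_2\ge2$.

Suppose that $L_k$ is nonzero in degree $1$.

- If $e_k=0$, then $L_k$ lies in the even degree $m_k$. So this does not occur.
- If $e_k=1$, then $m_k=2[kc]+1$, and (3.1) forces $m_k=1$. So $kc<1$.
- If $e_k=2$, then (3.3) forces $kc=1$.

In particular, $k_1\ge2$, $k_3\ge3$ and $c\le1/k_3$. If $k_3\ge4$, then $c\le1/4$. If $k_3=3$, then $k_1=2$ and $\{q_1,q_2\}=\{2,3\}$, so $c\in\pm\frac16+\mathbf Z$ and $c=1/6$. In both cases $0<2c\le1/2$. ∎

**Proof of Theorem 1.1.** By [Rab], $\mathcal T(\Sigma)$ is nonempty. Assume (F). By Theorem 1.3, the $\lambda_l$ are roots of unity of orders $q_1,q_2\ge2$, and $c\le1/4$.

We consider the problem with $g=1$, whose critical levels are $k/p$ with $k\equiv1\pmod p$. We have
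$$\mu'_k=2ck/p+O(1).$$
Indeed, the complexified Hessian of $y^k$ splits under $K_1\cong\mathbf Z_p$ into $p$ forms which differ only in their boundary conditions. So their indices differ by a bounded amount, and one of them is the Hessian at level $k/p$.

By Proposition 4.4, there are no finite bars for $g=1$. Hence the nonzero $L'_k$ occupy distinct even degrees. Those with $k/p\le t$ have degrees between $4$ and $2ct+O(1)$, so there are at most $ct+O(1)$ of them. Since there is one critical level per unit interval, it follows that
$$\text{the upper density of }\{k\mid L'_k\ne0\}\text{ in }1+p\mathbf Z\text{ is at most }c\le1/4.\tag{5.1}$$

Suppose that neither $q_1$ nor $q_2$ divides $k$. Then $\kappa_l^k\ne1$ for $l=1,2$, so $\nu'_k=0$. The parity of the index of a non-degenerate orbit is determined by the sign of $\det(I-B)$, where $B$ is its linearized Poincaré map. All the $\kappa_l$ lie on the unit circle, so this sign is positive for both the first and the $k$-th iterate. Hence $\mu'_k\equiv\mu'_1\pmod 2$, and $L'_k=\mathbf Q$ by Lemma 2.2(iv).

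It remains to count these $k$. If $p\mid q_l$, then no $k\equiv1\pmod p$ is divisible by $q_l$. Otherwise, divisibility by $q_l$ is independent of the residue modulo $p$. So the density of these $k$ in $1+p\mathbf Z$ is at least
$$1-\frac1{q_1}-\frac1{q_2}+\frac1{{\rm lcm}(q_1,q_2)}.$$
This equals $1/2$ if $q_1=q_2=2$. In all other cases it is at least $(1-1/q_1)(1-1/q_2)\ge1/3$. This contradicts (5.1). ∎

**Proof of Corollary 1.2.** The contact form lifts to a hypersurface $\Sigma\in\mathcal H_{st}(6)$ invariant under a free unitary action of $\mathbf Z_m$. By [ALM], some closed characteristic on $\Sigma$ is $\mathbf Z_m$-invariant. Theorem 1.1, applied to an element of prime order, gives another closed characteristic. Since the first is invariant, the two have different images in the lens space. ∎
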